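# Geometry and well-posedness for the motion of inextensible convex shells

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove local existence and uniqueness of smooth motions of an inextensible surface with positive curvature and a free edge. With bending stiffness, the only hypothesis is an ellipticity condition on the edge, which is automatic for isotropic spherical shells and non-Euclidean plates. Without bending stiffness, the problem is well posed if the edge is under tension and ill posed if the edge is compressed at some point. When both the ellipticity and the tension conditions hold, solutions converge as the stiffness tends to zero.

## 1. Introduction

This paper concerns the free motion $r(t,\cdot):M\to\mathbb R^3$ of a shell that can bend but cannot stretch:

$$
\begin{cases}
dr\odot dr=g,\\[2pt]
\displaystyle\int_M r_{tt}\cdot w+\epsilon^2\,\mathbf m:(\nabla^2w\cdot N)\,dA=0\quad\text{for all smooth }w\text{ with }dr\odot dw=0.
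\end{cases}\tag{E}
$$

Here $(M,g)$ is a smooth compact connected oriented surface with nonempty boundary, and its Gauss curvature $K$ is positive up to the boundary. We write $(du\odot dw)_{ij}=\frac12(\partial_iu\cdot\partial_jw+\partial_ju\cdot\partial_iw)$. The unit normal $N$ is chosen so that the second fundamental form $h=\nabla^2r\cdot N$ is positive definite. The bending energy is $\epsilon^2W$, where $0\le\epsilon\le1$,

$$W(r)=\int_Me(h)\,dA,\qquad \mathbf m=e_h(h),$$

and $e$ is a smooth function on the bundle of symmetric 2-tensors. The edge $\partial M$ is free.

Let $\mathcal I$ be the set of smooth isometric immersions of $(M,g)$, and let $T_r\mathcal I$ be the space of test fields in (E). For $\epsilon=0$, (E) is the geodesic equation of the $L^2$ metric on $\mathcal I$. For $\epsilon>0$ and quadratic $e$, it is Kirchhoff's nonlinear bending theory with inertia.

Two conditions on the edge govern the problem. Let $\mathbf t$ and $\nu$ be the unit tangent and conormal of $\partial M$. For $v\in T_r\mathcal I$ there is exactly one field $a=a(r,v)$ that is $L^2$-orthogonal to $T_r\mathcal I$ and satisfies $dr\odot da=-dv\odot dv$ (Section 3.2). It is the acceleration when $\epsilon=0$. The *edge tension condition* is

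$$a(r,v)\cdot N>0\quad\text{on }\partial M.\tag{ET}$$

The *bending condition* is that, on $\partial M$,

$$e_{hh}(\psi,\psi)-2\,\frac{\mathbf m(\nu,\nu)}{h(\mathbf t,\mathbf t)}\det\psi>0\quad\text{for all symmetric }\psi\ne0\text{ with }\operatorname{tr}_h\psi=0.\tag{B}$$

We prove that (E) is locally well posed for smooth data of any size, under (B) if $\epsilon>0$ and under (ET) if $\epsilon=0$. If $\epsilon=0$ and $a\cdot N<0$ at one point of the edge, there is no solution theory with a finite loss of derivatives. Under both conditions, solutions converge at the rate $\epsilon^2$ as $\epsilon\to0$. No symmetry is assumed, and $M$ may have any genus and any number of boundary components.

The theory of inextensional vibrations of shells goes back to Rayleigh [17]. The static nonlinear theory was derived from three-dimensional elasticity by Friesecke, James, Mora and Müller [7], and for non-Euclidean plates by Lewicka and Pakzad [12]. On convex caps, Lewicka, Mora and Pakzad [11] matched infinitesimal bendings with exact isometries. The dynamic models derived by Abels, Mora and Müller [1] and by Qin and Yao [16] are of von Kármán type, for small displacements, and do not impose the isometry constraint.

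For the constrained dynamics, the existence results known to us concern curves. Preston [14] proved local well-posedness for the whip, and Iguchi and Takayama [10] proved it for the hanging string. For surfaces, Bauer, Møller-Andersen and Preston [4] followed Arnold's picture of fluid motion [3] and derived the geodesic equation on the isometric immersions of a flat square. They asked for an extension to more general surfaces, pointing to the boundary conditions as the difficulty, and they left local existence open. We know of no published existence theorem for (E), with or without bending.

Our results supply both the manifold structure and the existence theory for all positively curved surfaces with boundary. They do not cover the flat flag of [4], nor the borderline case in which $\min_{\partial M}a\cdot N=0$.

The proof uses two techniques of Shatah and Zeng [18] for the free boundary Euler equations. One is to read the sign condition off the leading part of the curvature of the configuration space, computed by the Gauss equation. The other is to build energies from this curvature and the Hessian of the potential, so that the estimates are uniform in $\epsilon$. Condition (ET) plays the part of the Rayleigh–Taylor condition, whose failure causes ill-posedness for fluids [5].

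Two further ideas are borrowed. We avoid the loss of derivatives in the constraint through the cancellation used by Nirenberg [13] for Weyl's problem. We obtain higher regularity from invariance under reparametrization, as Ebin and Marsden [6] did, and combine it with Galerkin's method as in Günther and Prokert [8, 15]. The main new ingredient is a chart of $\mathcal I$, built from averaged boundary values, that is compatible with this invariance and whose differential is bounded down to $L^2$.

Section 2 computes the curvature of $\mathcal I$ and the Hessian of $W$. Section 3 constructs the chart. The theorems are stated and proved in Section 4. Section 5 gives examples, and Section 6 contains the elliptic estimates.

**Notations.** We write $\langle\cdot,\cdot\rangle$ for the $L^2(M)$ product and $|\cdot|_m$ for the $H^m(M)$ norm. A colon denotes full contraction, and $\operatorname{cof}\psi$ is the cofactor tensor, so that $\operatorname{cof}\psi:\psi=2\det\psi$. Throughout, $s=6$.

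A map between Banach spaces is *regular* if it is $C^\infty$ and it and each of its derivatives are bounded on bounded subsets of its domain. For maps that depend on $\epsilon$ or on a cut-off $n$, these bounds are understood to be uniform.

Near $\partial M$ we use coordinates $(\theta,\xi)$, $0\le\xi<2\xi_0$, in which each boundary component is $\{\xi=0,\ \theta\in\mathbb R/2\pi\mathbb Z\}$ and $dA=d\theta\,d\xi$. Let $\zeta(\xi)$ be a cut-off supported in this collar and equal to $1$ for $\xi\le\xi_0$. The flow $\Phi_\tau$ of $\zeta\partial_\theta$ preserves $dA$.

## 2. The geometry behind the edge conditions

System (E) is the Euler–Lagrange equation of $\int(\frac12\langle r_t,r_t\rangle-\epsilon^2W)\,dt$ on $\mathcal I$. In this section $r$ depends on two parameters and keeps its induced metric. Its first derivatives in the parameters are $Y,Z$, and its mixed second derivative is $w$. Thus

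$$dr\odot dY=dr\odot dZ=0,\qquad dr\odot dw=-dY\odot dZ.\tag{2.1}$$

**Computing the normal space.** Let $\sigma$ be a symmetric tensor with $\sigma\nu=0$ on $\partial M$, and put $\operatorname{div}(\sigma\,dr)=\sigma:\nabla^2r+(\operatorname{div}\sigma)\cdot dr$. Then

$$\langle\operatorname{div}(\sigma\,dr),u\rangle=-\int_M\sigma:(dr\odot du)\,dA\quad\text{for all }u\in H^1.\tag{2.2}$$

Such fields are therefore normal to $\mathcal I$. Lemma 3.3 shows that $a=\operatorname{div}(\sigma\,dr)$ for a unique stress $\sigma$. On the edge we have

$$\sigma=\lambda\,\mathbf t\otimes\mathbf t,\qquad a\cdot N=\lambda\,h(\mathbf t,\mathbf t).\tag{2.3}$$

Hence (ET) says that the tension $\lambda$ along the edge is positive.

**Computing the curvature.** By (2.1) and (2.2),

$$\langle\operatorname{div}(\sigma\,dr),w\rangle=\int_M\sigma:(dY\odot dZ)\,dA.\tag{2.4}$$

This is the product of second fundamental forms that gives the leading term in the Gauss equation for $\mathcal I\subset L^2$. Infinitesimal bendings solve an elliptic system, so at high frequency they concentrate at the edge. Only the sign of $\lambda$ will therefore matter.

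**Computing the Hessian of $W$.** Differentiating $\nabla^2r=hN$ gives

$$\nabla^2Y=h_YN+hN_Y,\qquad h_Y=\nabla^2Y\cdot N,\qquad h_{YZ}=\nabla^2w\cdot N+(N_Y\cdot N_Z)h,\tag{2.5}$$

where $N_Y$ is of first order in $Y$. Since $\det h$ does not vary,

$$\operatorname{cof}h:h_Y=0,\qquad\operatorname{cof}h:h_{YZ}=-\operatorname{cof}h_Y:h_Z.$$

Put $\chi=\zeta\,\mathbf m(d\xi,d\xi)/\operatorname{cof}h(d\xi,d\xi)$ and $\mathbf m_1=\mathbf m-\chi\operatorname{cof}h$. The mixed second derivative of $W$ is then

$$\int_M e_{hh}(h_Y,h_Z)-\chi\operatorname{cof}h_Y:h_Z+\mathbf m_1:h_{YZ}\;dA.\tag{2.6}$$

On the edge, $\chi=\mathbf m(\nu,\nu)/h(\mathbf t,\mathbf t)$ and $\mathbf m_1(\nu,\nu)=0$. So when we integrate $\mathbf m_1:(\nabla^2w\cdot N)$ by parts, the boundary term contains only the tangential derivative of $w$. Integrating by parts again, in $M$ and along $\partial M$, we get

$$\Big|\int_M\mathbf m_1:(\nabla^2w\cdot N)\,dA\Big|\le C|\mathbf m_1N|_{C^2}\big(|w|_0+|w|_{L^2(\partial M)}\big)\le C|\mathbf m_1N|_{C^2}|w|_{3/4}.\tag{2.7}$$

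The first two terms of (2.6) are the form in (B), and (2.7) will show that the third is of lower order.

## 3. The geometry of the space of isometric immersions

Fix $r_*\in\mathcal I$. Put $Lw=dr_*\odot dw$ and $\mathcal T^m=\{w\in H^m:Lw=0\}$. Lemmas 6.1 and 6.2 provide the following objects.

* A symmetric bilinear map $B$ with $LB(u,w)=du\odot dw$ and
$$|B(u,w)|_m\le C|u|_s|w|_m\quad(m=0,\dots,s),\qquad|B(u,w)|_{3/4}\le C|u|_{15/8}|w|_{15/8}.\tag{3.1}$$
* A Hilbert scale $X^m=PH^{m-1/2}(\partial M)\oplus\mathbb R^d$, where $P$ removes finitely many Fourier modes. Its norms are also written $|\cdot|_m$, and $X^{-m}$ is dual to $X^m$. The translations $S_\tau$ act isometrically on the first summand and trivially on the second, with generator $\partial_\theta$.
* A map $\ell$, bounded from $H^m$ to $X^m$ for all $m\ge0$, whose restriction to $\mathcal T^m$ has a bounded inverse $\mathcal H$ for $m=0,\dots,s$. The operators $\ell_\tau w=S_\tau\ell(w\circ\Phi_{-\tau})$ are smooth in $\tau$ in operator norm.

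### 3.1. An invariant chart

Write $g_\tau=\Phi_\tau^*g$. A prime denotes a derivative in $x$.

**Proposition 3.1.** *There are a set $\mathcal O=\{|\tau|<c,\ |x|_s<c\}\subset\mathbb R\times X^s$ and a regular map $R:\mathcal O\to H^s$ with the following properties.*

1. *$R(\tau,x)$ induces the metric $g_\tau$, and $R(\tau,0)=r_*\circ\Phi_\tau$. Every isometric immersion $r$ of $(M,g)$ that is close to $r_*$ in $H^s$ equals $R(0,\ell(r-r_*))$.*
2. *$R(\tau+\tau',S_{\tau'}x)=R(\tau,x)\circ\Phi_{\tau'}$.*
3. *$R'$ is regular with values in $\mathcal L(X^m,H^m)$ for $0\le m\le s$. For integer $m$ it maps onto $\{w\in H^m:dR\odot dw=0\}$, with inverse $\ell_\tau$.*
4. *$R''$ is regular with values in the bilinear maps $X^{15/8}\times X^{15/8}\to H^{3/4}$.*

*Proof.* Let $\Psi(\rho)=\rho+\frac12B(\rho,\rho)$ and $\rho_\tau=r_*\circ\Phi_\tau-r_*$. The metric induced by $r_*+\rho$ is $g+2L\Psi(\rho)$. The operator $Q=I-\mathcal H\ell$ is a projection of $H^m$ with kernel $\mathcal T^m$. Define

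$$\mathcal F(\tau,\rho)=Q\big(\Psi(\rho)-\Psi(\rho_\tau)\big)+\mathcal H\ell_\tau(\rho-\rho_\tau).$$

Then $\mathcal F(\tau,\rho)=\mathcal Hx$ holds exactly when $r_*+\rho$ induces $g_\tau$ and $\ell_\tau(\rho-\rho_\tau)=x$. By (3.1),

$$D_\rho\mathcal F=I+QB(\rho,\cdot)+\mathcal H(\ell_\tau-\ell)$$

is close to the identity on each of $H^0,\dots,H^s$ when $|\tau|+|\rho|_s$ is small. Let $\mathcal K$ be its inverse, which is bounded on the intermediate spaces by interpolation.

The implicit function theorem gives a unique small solution $\rho(\tau,x)$, and we set $R=r_*+\rho$. Statements 1 and 2 follow from uniqueness. Moreover,

$$R'=\mathcal K\mathcal H,\qquad\partial_\tau R=-\mathcal K\partial_\tau\mathcal F,\qquad R''(y,z)=-\mathcal KQB(R'y,R'z).$$

These formulas and (3.1) give all the regularity claims by induction. Finally, $dR\odot dw=L(w+B(\rho,w))$ vanishes exactly when $D_\rho\mathcal F\,w=\mathcal H\ell_\tau w$. This completes the proof of 3. $\square$

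By Lemma 6.3, $R(0,\cdot)$ takes smooth curves in $X^\infty=\bigcap X^m$ to smooth curves in $\mathcal I$. In particular $R'X^\infty=T_r\mathcal I$ at smooth points.

Call a map $F(\tau,u)$ *equivariant* if $F(\tau+\tau',S_{\tau'}u)=S_{\tau'}F(\tau,u)$. Here $u$ is a tuple of elements of the scale, and its first entry $x$ satisfies $(\tau,x)\in\mathcal O$.

**Lemma 3.2.** *An equivariant map that is regular from $X^j$ to $X^m$ is regular from $X^{j+k}$ to $X^{m+k}$ for every integer $k\ge0$.*

*Proof.* Differentiating in $\tau'$ gives $\partial_\theta F=\partial_\tau F+D_uF[\partial_\theta u]$. The right side is regular from $X^{j+1}$ to $X^m$, and $|F|_{m+1}\simeq|F|_m+|\partial_\theta F|_m$. Now iterate. $\square$

The kinetic energy is given by the form $G(y,z)=\langle R'y,R'z\rangle$. By Proposition 3.1, $G$ is a uniformly positive operator on $X^0$, and $G$ and $G^{-1}$ are regular on $\mathcal O$.

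### 3.2. The stress

Let $\Sigma$ be the Hilbert space of symmetric tensors $\sigma\in H^2$ with $\operatorname{div}\sigma\in H^2$ and $\sigma\nu=0$ on $\partial M$. Here $\operatorname{div}$ and $\nu$ always refer to the fixed metric $g$.

**Lemma 3.3.** *After shrinking $\mathcal O$, the map $(\sigma,y)\mapsto\operatorname{div}(\sigma\,dR)+R'y$ is an isomorphism $\Sigma\times X^2\to H^2$ whose inverse is regular in $(\tau,x)$. The two summands are orthogonal in $L^2$.*

*Proof.* Orthogonality is (2.2). The map is regular in operator norm, so it is enough to invert it at $(\tau,x)=(0,0)$. We use the operators $\mathcal D$ and $\mathcal G$ of Section 6.1.

Suppose $\operatorname{div}(\sigma\,dr_*)=0$. Then $\sigma:h=0$ and $\mathcal D^*\sigma=0$. By (2.3), $\sigma=0$ on $\partial M$. Hence $\sigma=0$, which proves injectivity.

Let $u\in H^2$ and $y(\tau,u)=G(\tau,0)^{-1}R'(\tau,0)^*u\in X^0$. Then $\mathcal Hy(0,u)$ is the orthogonal projection of $u$ onto $\mathcal T^0$. The curve $S_\tau y(0,u)=y(\tau,u\circ\Phi_\tau)$ is $C^2$ in $X^0$, so $y(0,u)\in X^2$. Subtracting the projection, we may assume $u\perp\mathcal T^0$.

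Choose a smooth symmetric tensor $\varsigma$ with $\varsigma:h=1$ and $\varsigma\nu=0$ on $\partial M$, and put $\sigma_1=(u\cdot N)\varsigma$. The field $u_1=u-\operatorname{div}(\sigma_1dr_*)$ is tangential and lies in $H^1$. It is orthogonal to $\mathcal T^0$, that is, to $\ker\mathcal D\cap H^1$. Put $\sigma_2=-\mathcal G\mathcal Du_1\in H^2\cap H^1_0$. Then

$$u_1-\operatorname{div}\sigma_2=u_1-\mathcal D^*\mathcal G\mathcal Du_1$$

belongs to $\ker\mathcal D\cap H^1$ and is orthogonal to it, so it vanishes. Thus $u=\operatorname{div}(\sigma\,dr_*)$ with $\sigma=\sigma_1+\sigma_2$. Since $\operatorname{div}\sigma$ is the tangential part of $u$, we have $\sigma\in\Sigma$. $\square$

For $p\in X^s$, define $\sigma(\tau,x,p)\in\Sigma$ and $\Gamma(\tau,x,p)\in X^2$ by

$$R''(p,p)=\operatorname{div}(\sigma\,dR)+R'\Gamma.\tag{3.2}$$

Both are regular on $\mathcal O\times X^s$, and $\Gamma=G^{-1}R'^*R''(p,p)$ is equivariant. If $\tau=0$ and $x,p\in X^\infty$, then $\Gamma\in X^\infty$ by Lemma 3.2. In that case $\operatorname{div}(\sigma\,dR)$ is smooth, and by (2.1) it is the field $a(R,R'p)$ of the introduction.

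### 3.3. The equation and its linearization

Let $V(\tau,x)$ be the bending energy of $R(\tau,x)$ for the density $\Phi_\tau^*e$. By (2.5), $V'$ is regular from $X^s$ to $X^{-2}$, and it is equivariant. Put

$$J=G^{-1}V',\qquad F=-\Gamma-\epsilon^2J.$$

By Lemma 3.2,

$$J\text{ and }F\text{ are regular from }X^{8+m}\text{ to }X^m\text{ for all integers }m\ge0.\tag{3.3}$$

Define an equivariant map $\Lambda(\tau,x,p,b)$, regular from $X^8$ to $X^0$, by

$$\Lambda[z]=\langle R'b+R''(p,p),R'z\rangle+\epsilon^2V'z=G(b-F,z).$$

For smooth $r=R(0,x)$, system (E) is equivalent to $\Lambda(0,x,x_t,x_{tt})=0$, that is, to $x_{tt}=F(0,x,x_t)$.

We differentiate $\Lambda$ in $(x,p,b)$ in the direction $(y,y_1,y_2)$ and use (3.2) and (2.4). The result is

$$D\Lambda(y,y_1,y_2)[z]=G(y_2,z)+\mathcal C_1(y_1,z)+\mathcal C_0(y,z)+A(y,z).\tag{3.4}$$

The forms

$$\mathcal C_1(y,z)=2\langle R''(p,y),R'z\rangle,\qquad\mathcal C_0(y,z)=\langle R''(b,y)+R'''(p,p,y),R'z\rangle$$

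are regular on $\mathcal O\times X^s\times X^s$ as forms on $X^0$. The form $A$ is symmetric and equals $A_0+\mathcal N(b+\Gamma)$, where

$$A_0(y,z)=\int_M\sigma:(dR'y\odot dR'z)\,dA+\epsilon^2V''(y,z),\qquad\mathcal N(q)(y,z)=\langle R'q,R''(y,z)\rangle.$$

The integral is regular as a form on $X^1$, because $\Sigma\subset C^0$. By (2.5)–(2.7) and Proposition 3.1, $V''$ is regular as a form on $X^2$. Here we use that $h\in H^4\subset C^2$. Finally, $\mathcal N$ is regular as a trilinear form with

$$|\mathcal N(q)(y,z)|\le C|q|_0|y|_{15/8}|z|_{15/8}.\tag{3.5}$$

## 4. Main results

**Definition of the energies and statements of the theorems.** For a curve $x(t)$, write $\partial^\alpha=\partial_t^{\alpha_0}\partial_\theta^{\alpha_1}$ and

$$\|y\|^2=|y|_1^2+\epsilon^2|y|_2^2,\qquad\mathcal E_k=\sum_{|\alpha|\le k}|\partial^\alpha x_t|_0^2+\|\partial^\alpha x\|^2.$$

Thus $\mathcal E_k$ controls $|\partial_t^ix|_m$ for $i+m\le k+1$.

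Give $T\mathcal I$ the $C^\infty$ topology. We say that (E) is *well posed at $(r_*,v_*)\in T\mathcal I$ for $\epsilon\in\mathcal J$* if there are $T>0$ and a neighborhood $\mathcal U$ of $(r_*,v_*)$ with the following property. For all data $(r,r_t)(0)\in\mathcal U$ and all $\epsilon\in\mathcal J$, there is a unique solution in $C^\infty([0,T]\times M)$, and it depends continuously on the data and on $\epsilon$.

The solutions have *finite loss* if there is $l$ such that, for every $m$, data in $\mathcal U$ that are bounded in $C^{m+l}$ give solutions with $(r,r_t)(t)$ bounded in $C^m$ on $[0,T]$.

**Theorem 4.1.** *If (B) holds at $r_*$, then for every $v_*\in T_{r_*}\mathcal I$ and $\epsilon_0\in(0,1]$, system (E) is well posed at $(r_*,v_*)$ for $\epsilon\in[\epsilon_0,1]$.*

**Theorem 4.2.** *Let $\epsilon=0$ and $(r_*,v_*)\in T\mathcal I$.*

*(a) If (ET) holds at $(r_*,v_*)$, then (E) is well posed there, with finite loss.*

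*(b) If $a(r_*,v_*)\cdot N<0$ at some point of $\partial M$, then there are no $T>0$ and $\mathcal U$ such that all data in $\mathcal U$ have smooth solutions on $[0,T]$ with finite loss.*

**Theorem 4.3.** *If (B) and (ET) hold at $(r_*,v_*)$, then (E) is well posed there for $\epsilon\in[0,1]$. Moreover, let $r^0$ be a smooth solution for $\epsilon=0$ on any interval $[0,T]$, along which (B) and (ET) hold. For small $\epsilon$, the solution $r^\epsilon$ with the same data exists on $[0,T]$. It converges to $r^0$ in $C^\infty([0,T]\times M)$, and*

$$\sup_{[0,T]}\big(|r^\epsilon-r^0|_1+|r^\epsilon_t-r^0_t|_0\big)\le C\epsilon^2.$$

We prove the three well-posedness statements together. Let $\mathcal J$ be $[\epsilon_0,1]$, $\{0\}$ or $[0,1]$, with the corresponding hypotheses, and put $p_*=\ell v_*$.

**Proposition 4.4.** *There are $\eta,c,C>0$ such that $A_0(y,y)\ge c\|y\|^2-C|y|_0^2$ whenever $\tau=0$, $|x|_s+|p-p_*|_s\le\eta$ and $\epsilon\in\mathcal J$.*

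*Proof.* The two parts of $A_0$ are continuous as forms on $X^1$ and $X^2$, so we may take $(x,p)=(0,p_*)$. Let $Y=\mathcal Hy$. By interior ellipticity of $\mathcal D$, every Sobolev norm of $Y$ outside a collar $\{\xi<\xi_1\}$ is at most $C(\xi_1)|y|_0$.

Assume (ET). By (2.3) and the continuity of $\sigma$, in this collar we have

$$\sigma:(dY\odot dY)\ge c|\partial_\theta Y|^2-o(1)|dY|^2\qquad(\xi_1\to0).$$

For small $\xi_1$, estimate (6.1) gives $\int\sigma:(dY\odot dY)\ge c|y|_1^2-C|y|_0^2$.

Assume (B). By (2.5)–(2.7) and Proposition 3.1(4),

$$V''(y,y)=\int_Me_{hh}(h_Y,h_Y)-2\chi\det h_Y\;dA+O(|y|_{15/8}^2).$$

Since $\operatorname{tr}_hh_Y=0$, the integrand is at least $c|h_Y|^2$ in a thin collar. Also $|Y|_2\le C(|h_Y|_0+|Y|_1)$ by (2.5). Interpolation gives $V''(y,y)\ge c|y|_2^2-C|y|_0^2$.

These two bounds settle the cases $\mathcal J=\{0\}$ and $\mathcal J=[0,1]$. If $\epsilon\ge\epsilon_0$, the stress term is $O(|y|_1^2)$ and is absorbed by interpolation. $\square$

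By (3.5) and interpolation, the same lower bound holds for $A_0-\epsilon^2\mathcal N(J)$, with $C$ depending on $|x|_8$.

### Proof of well-posedness

*Step 1. Galerkin approximation.* Let $\Pi_n$ be the projection onto the Fourier modes of order at most $n$, together with $\mathbb R^d$. Let $X_n$ be its range and $G_n=\Pi_nG|_{X_n}$. For $x(t)\in X_n$, the equation $\Pi_n\Lambda(0,x,x_t,x_{tt})=0$ is the ordinary differential equation

$$x_{tt}=F_n(0,x,x_t),\qquad F_n=G_n^{-1}\Pi_nGF.$$

We solve it with data $\Pi_n\ell(r(0)-r_*)$ and $\Pi_n\ell r_t(0)$.

The map $F_n$ is equivariant, so (3.3) holds for it uniformly in $n$. In particular, each $\mathcal E_k(0)$ is bounded by finitely many derivatives of the data, uniformly in $n$ and $\epsilon$. Moreover,

$$F_n-F=(G_n^{-1}\Pi_nG-I)(I-\Pi_n)F,$$

so $n^2(F_n-F)$ is regular from $X^{10}$ to $X^0$. Along the approximate solution,

$$A=A_0-\epsilon^2\mathcal N(J)+\mathcal N(F_n-F).$$

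On $X_n$ we have $|y|_{15/8}\le Cn^{7/8}|y|_1$. By (3.5), the last term and all its derivatives are therefore $O(n^{-1/4})$ as forms on $(X_n,|\cdot|_1)$. It follows that $A$ is regular on $X^{10}$ as a form on $(X_n,\|\cdot\|)$. If $(x,x_t)$ is bounded in $X^{10}$, $|x|_s+|x_t-p_*|_s\le\eta$, and $n$ is large, then

$$A(y,y)\ge c\|y\|^2-C|y|_0^2\qquad(y\in X_n).\tag{4.1}$$

*Step 2. The differentiated equation.* By equivariance, $U(t,\tau)=(\tau,S_\tau x,S_\tau x_t,S_\tau x_{tt})$ satisfies $\Pi_n\Lambda(U)=0$. Let $|\alpha|=k\ge26$, and apply $\partial_t^{\alpha_0}\partial_\tau^{\alpha_1}$ at $\tau=0$.

In each term of the chain rule, at most one copy of $U$ receives more than $k/2$ derivatives. Group the terms according to that copy and use (3.4). For $z\in X_n$ we obtain

$$
\begin{aligned}
\sum_{\beta\le\alpha,\ |\beta|>k/2}\binom\alpha\beta\Big[&G^{\alpha-\beta}(\partial^\beta x_{tt},z)+\mathcal C_1^{\alpha-\beta}(\partial^\beta x_t,z)\\
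&+\mathcal C_0^{\alpha-\beta}(\partial^\beta x,z)+A^{\alpha-\beta}(\partial^\beta x,z)\Big]=\mathcal R_\alpha[z].
\end{aligned}\tag{4.2}
$$

Superscripts denote derivatives in $(t,\tau)$ of the forms evaluated along $U$. The remainder $\mathcal R_\alpha\in X^0$ contains only derivatives of $U$ of order at most $k/2$.

The remainder, the coefficient forms, and one more time derivative of these forms are controlled by derivatives of $U$ of order at most $k/2+1$ in $X^{10}$. These are controlled by $\mathcal E_{k-1}$, because $k/2+13\le k$. Constants in the next step may depend on a bound for $\mathcal E_{k-1}$.

*Step 3. The energy inequality.* Put $y=\partial^\alpha x$ and take $z=y_t$ in (4.2). The terms with $\mathcal C_0$ and $\mathcal C_1$, and the terms with $G$ for $\beta\ne\alpha$, are $O(\mathcal E_k)$. For $\beta\neq\alpha$,

$$A^{\alpha-\beta}(\partial^\beta x,y_t)=\frac d{dt}\big[A^{\alpha-\beta}(\partial^\beta x,y)\big]-(\partial_tA^{\alpha-\beta})(\partial^\beta x,y)-A^{\alpha-\beta}(\partial^\beta x_t,y).$$

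The last two terms are $O(\mathcal E_k)$, since $\|\partial^\beta x_t\|^2\le\mathcal E_k$. Define

$$\widetilde{\mathcal E}_k=C'\mathcal E_{k-1}+\sum_{|\alpha|=k}\Big[\tfrac12G(y_t,y_t)+\tfrac12A(y,y)+\sum_{\beta<\alpha,\ |\beta|>k/2}\binom\alpha\beta A^{\alpha-\beta}(\partial^\beta x,y)\Big].$$

The inner sum is $O(\mathcal E_{k-1}^{1/2}\mathcal E_k^{1/2})$, and $|y|_0^2\le C\mathcal E_{k-1}$. By (4.1), $\widetilde{\mathcal E}_k\simeq\mathcal E_k$ for a large constant $C'$. Since $|\frac d{dt}\mathcal E_{k-1}|\le C\mathcal E_k$, we conclude that

$$\frac d{dt}\widetilde{\mathcal E}_k\le C(1+\widetilde{\mathcal E}_k).\tag{4.3}$$

Choose $\mathcal U$ so that, for large $n$, the approximate data satisfy $\mathcal E_{26}(0)\le M_0$ and $|x|_s+|x_t-p_*|_s\le\eta/2$. As long as

$$\mathcal E_{25}\le M_0+1,\qquad|x|_s+|x_t-p_*|_s\le\eta,$$

inequality (4.3) bounds $\mathcal E_{26}$, and hence the rates of change of both quantities. These inequalities therefore persist up to a time $T$ independent of $n$, of $\epsilon\in\mathcal J$, and of the data in $\mathcal U$.

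By induction on $k$, (4.3) bounds every $\mathcal E_k$ on $[0,T]$. A subsequence converges in $C^\infty([0,T];X^\infty)$ to a solution of $x_{tt}=F$. By Lemma 6.3, $r=R(0,x)$ is a smooth solution of (E).

*Step 4. Differences.* Let $x^1,x^2$ be smooth solutions in the chart, with parameters $\epsilon_1,\epsilon_2$. Suppose that $(x^2,x^2_t)$ is bounded in $X^{16}$, and put $y=x^2-x^1$. Below, $F$ and the forms are taken with parameter $\epsilon_2$, at $(0,x^1,x^1_t)$ and $b=F$. By (3.3) and Taylor's formula,

$$|y_{tt}-DF[y,y_t]|_0\le C\big(|y|_8^2+|y_t|_8^2+|\epsilon_2^2-\epsilon_1^2|\big).$$

We have $|y|_8^2\le|y|_0|y|_{16}\le C|y|_0$, and likewise for $y_t$. Differentiating the identity $\Lambda(0,x,p,F)=0$ and using (3.4), we find

$$|G(y_{tt},z)+A(y,z)|\le C\big(|y|_0+|y_t|_0+|\epsilon_2^2-\epsilon_1^2|\big)|z|_0,\tag{4.4}$$

where $A=A_0-\epsilon_2^2\mathcal N(J)$. No sign condition has been used in (4.4).

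Now let $x^1$ be a solution from Step 3 and let $\epsilon_2\in\mathcal J$. Taking $z=y_t$ and using Proposition 4.4 gives

$$|y_t(t)|_0+\|y(t)\|\le C\big(|y_t(0)|_0+\|y(0)\|+|\epsilon_2^2-\epsilon_1^2|\big).\tag{4.5}$$

Any smooth solution stays in the chart for a short time after it agrees with $x^1$, so (4.5) proves uniqueness. Together with the bounds on all $\mathcal E_k$ and Lemma 6.3, it also proves continuous dependence. This establishes Theorem 4.1 and the well-posedness claims in Theorems 4.2(a) and 4.3. $\square$

### Proof of finite loss in Theorem 4.2(a)

Let $\epsilon=0$ and $\mathfrak e_k=|x|_{k+1}^2+|x_t|_k^2$. Identity (4.2) holds for the exact solution and all $z\in X^\infty$. Take $\alpha=(0,k)$ with $k\ge54$. By (3.3) and the equation, the coefficients and their time derivatives are controlled by $(x,x_t)\in X^{k/2+26}$, and hence by $\mathfrak e_{k-1}$.

Take $z=\partial_\theta^{k-2}x_{tt}$ in (4.2). Invariance gives

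$$G(\partial_\theta u,z)=-G(u,\partial_\theta z)-G^{(0,1)}(u,z),$$

which we apply with $u=\partial_\theta^{k-1}x_{tt}=\partial_\theta z$. This yields

$$|x_{tt}|_{k-1}^2\le C|x_{tt}|_{k-1}\big(|x_{tt}|_{k-2}+\mathfrak e_k^{1/2}+1\big).$$

By interpolation, $|x_{tt}|_{k-1}\le C(1+\mathfrak e_k^{1/2})$.

Step 3 now closes with this single $\alpha$ and with $\mathfrak e_k$ in place of $\mathcal E_k$. By induction, $\sup_t\mathfrak e_k$ is bounded in terms of $\mathfrak e_k(0)$ and $\sup_t\mathfrak e_{53}$. The latter is bounded by a fixed norm of the data. Lemma 6.3, applied to the line through $x$ in the direction $x_t$, converts these into $C^m$ bounds at a fixed cost in derivatives. $\square$

### Proof of the convergence in Theorem 4.3

By compactness, we can divide $[0,T]$ into finitely many intervals, each covered by one application of the well-posedness statement with $\mathcal J=[0,1]$. Continuous dependence, applied successively, gives existence of $r^\epsilon$ and convergence in $C^\infty$.

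By Proposition 3.1, in each chart $|y_t|_0+\|y\|$ is comparable to

$$|r_t^\epsilon-r_t^0|_0+|r^\epsilon-r^0|_1+\epsilon|r^\epsilon-r^0|_2.$$

The rate follows by applying (4.5) on each interval. $\square$

### Proof of Theorem 4.2(b)

Suppose that $T$, $\mathcal U$ and $l$ exist, and let $x^1$ be the solution with data $(0,p_*)$. We perturb it by a wave packet and use a logarithmic convexity argument, in the manner of Agmon and Nirenberg [2].

*Step 1. Wave packets.* Let $\kappa(\theta)\not\equiv0$ be smooth and supported in an arc on which $\lambda<0$. With $\ell^\flat$ as in Lemma 6.2, define $Y_k\in T_{r_*}\mathcal I$ by

$$\ell^\flat Y_k=\big(P\partial_\theta(k^{-1/2}\kappa\cos k\theta),\,0\big).$$

Then $|Y_k|_j\simeq k^j$ for every integer $j\ge0$ and large $k$.

Outside the support of $\kappa$, the boundary value of $Y_k\cdot\partial_\theta r_*$ is a bounded trigonometric polynomial of fixed degree. Apply the estimate in (F1) of Section 6.1 to a cut-off multiple of $Y_k\cdot dr_*$. It shows that $Y_k$ is bounded in $H^1$ outside any neighborhood of $\operatorname{supp}\kappa$ in $M$.

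By (6.1), the $L^2$ norm of $\partial_\theta Y_k$ in that neighborhood is at least $ck$ for large $k$, with $c$ independent of the neighborhood. Choose the neighborhood small and use (2.3). Then $\phi_k=\ell Y_k$ satisfies, at $t=0$,

$$|\phi_k|_0\simeq1,\qquad|\phi_k|_j\le C_jk^j,\qquad A(\phi_k,\phi_k)\le-ck^2.$$

Fix $m\ge4(l+9)$ so large that $\mathcal U$ contains a $C^m$ neighborhood of $(r_*,v_*)$ in $T\mathcal I$. Let $\delta=k^{-m-l-9}$, and consider the data

$$(\delta\phi_k,\ p_*+c_1k\delta\phi_k),$$

where $c_1>0$ is small and fixed. They are bounded in $X^{m+l+8}$. By Lemma 6.3 and interpolation, the corresponding points of $T\mathcal I$ converge to $(r_*,v_*)$ in $C^{m+l}$.

By assumption, they launch solutions with $(r,r_t)$ bounded in $C^m$. These stay in the chart for a time independent of $k$. Their differences $y$ from $x^1$ have $(y,y_t)$ bounded in $X^m$ and satisfy (4.4).

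*Step 2. Growth.* Put

$$I_0=G(y,y),\quad I_1=G(y,y_t),\quad I_2=G(y_t,y_t),\quad H=I_2+A(y,y),\quad\varrho=I_1/I_0.$$

Initially $I_0\simeq\delta^2$ and $\varrho=c_1k$, and $H\le0$ because $c_1$ is small. By (4.4), with dots for time derivatives,

$$\dot I_0=2I_1+O(I_0),\qquad\dot I_1=2I_2-H+O\big(I_0+\sqrt{I_0I_2}\big),\qquad\dot H\le C(I_2+|y|_1^2).$$

Let $[0,t_1]$ be the largest subinterval of $[0,k^{-3/4}]$ on which $\varrho\ge c_1k/2$. On it, $\dot I_0\ge I_1\ge c_1kI_0/2$ for large $k$. Therefore

$$I_0\ge c\delta^2,\qquad\int_0^tI_1\le I_0(t),\qquad\int_0^tI_0\le CI_0(t)/k.$$

Interpolation with the bound in $X^m$ gives

$$|y|_1\le C\delta^{-1/m}|y|_0\le Ck^{5/4}|y|_0.$$

Since $\dot I_1\ge I_2-H-CI_0$, we have $\int_0^tI_2\le I_1(t)+\int_0^t(H+CI_0)$. Hence

$$H(t)\le C\big(I_1(t)+k^{3/2}I_0(t)\big)+C\int_0^t\max(H,0).$$

Gronwall's inequality yields $H\le C(\varrho+k^{3/2})I_0$.

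Let $\varrho_1=\sqrt{I_2/I_0}$. By the Cauchy–Schwarz inequality, $\varrho_1\ge\varrho$. As $\varrho$ is large,

$$\dot\varrho\ge2\varrho_1^2-2\varrho^2-C\varrho_1-H/I_0\ge-C(\varrho+k^{3/2}).$$

So $\varrho(t)\ge c_1ke^{-Ct}-Ck^{3/4}>c_1k/2$ on $[0,t_1]$, which forces $t_1=k^{-3/4}$. Then

$$I_0(t_1)\ge c\,\delta^2\exp(c_1k^{1/4}/2)\to\infty.$$

This contradicts the boundedness of $y$. $\square$

## 5. Examples of shells with stable and unstable edges

### 5.1. Case 1: with bending stiffness

Consider the isotropic energy with Poisson ratio $\mu\in(-1,1)$ and natural curvature $h^\natural$:

$$e(h)=\tfrac12(1-\mu)|h-h^\natural|^2+\tfrac12\mu\big(\operatorname{tr}(h-h^\natural)\big)^2.$$

The form in (B) equals

$$(\operatorname{tr}\psi)^2-2\,\frac{\operatorname{tr}h-h^\natural(\nu,\nu)-\mu h^\natural(\mathbf t,\mathbf t)}{h(\mathbf t,\mathbf t)}\det\psi.$$

If $\psi\ne0$ and $\operatorname{tr}_h\psi=0$, then $\det\psi<0$. So (B) holds when the numerator is positive on $\partial M$. This covers three cases.

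* Non-Euclidean plates, $h^\natural=0$, in every configuration.
* Spherical shells, $h^\natural=\sqrt K\,g$, in every configuration, since $\operatorname{tr}h\ge2\sqrt K$.
* Any naturally convex shell, as long as $h$ is close to $h^\natural$ on the edge.

In the first two cases, Theorem 4.1 applies to all smooth data.

### 5.2. Case 2: without bending stiffness

Let $r=(r_1,r_2,r_3)$ be the inclusion of the cap $\{r_3\ge c\}$ of the unit sphere, where $-1<c<1$. Then $N=-r$. For the rigid velocity $v=\Omega\times r$, the field $a$ is $\Omega\times(\Omega\times r)$ minus its projection onto the infinitesimal bendings.

This projection commutes with the symmetries of the cap. Use polar coordinates $(\vartheta,\varphi)$ and consider fields that are symmetric under $\varphi\mapsto-\varphi$. In each angular mode, $Lw=0$ is a $2\times2$ system of ordinary differential equations in $\vartheta$, or a scalar equation in mode $0$. The solutions regular at the pole are the multiples of $(0,0,1)$ in mode $0$. In mode $2$ they are the multiples of Rayleigh's field

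$$w=\tan^2\tfrac\vartheta2\,\Big((2+\cos\vartheta)\cos2\varphi\;r-\sin\vartheta\,(\cos2\varphi\;\hat\vartheta+\sin2\varphi\;\hat\varphi)\Big).$$

For $\Omega=(0,0,1)$ the projection vanishes, and $a\cdot N=1-c^2>0$ on the edge. Thus the spinning cap is an exact solution that satisfies (ET).

For $\Omega=(1,0,0)$ we have

$$\Omega\times(\Omega\times r)=-\big(\tfrac{r_1}2,\tfrac{r_2}2,r_3\big)+\tfrac12(r_1,-r_2,0).$$

The mean of $r_3$ is $(1+c)/2$. Also $\langle(r_1,-r_2,0),w\rangle=\pi(1-c)^3$ and $\langle w,w\rangle=\pi I(c)$, where

$$I(c)=\int_c^1\frac{(1-z)^2(6+4z-z^2)}{(1+z)^2}\,dz.$$

Therefore, on the edge,

$$a\cdot N=\frac{1-c}2-\frac12\Big(1-c^2-\frac{(2+c)(1-c)^4}{(1+c)I(c)}\Big)\cos2\varphi.$$

As $c\to-1$ we have $(1+c)I(c)\to4$, so $a\cdot N\to1+2\cos2\varphi$. This is Kirsch's classical profile for the stress around a hole, and it changes sign. Theorem 4.2(b) therefore applies to a sphere with a small hole that is set spinning about an axis perpendicular to the axis of the hole.

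## 6. Appendix: Elliptic estimates

### 6.1. Infinitesimal bendings

For a field $w$ along $r_*$, put $\omega=w\cdot dr_*$ and $f=w\cdot N$. Then $Lw=\operatorname{sym}\nabla\omega-fh$. Let $\mathcal D\omega$ be the orthogonal projection of $\operatorname{sym}\nabla\omega$ onto the rank two bundle $h^\perp=\{\psi:\psi:h=0\}$. Its formal adjoint is $\mathcal D^*=-\operatorname{div}$.

In coordinates that are isothermal for $h$, both $\mathcal D$ and $\mathcal D^*$ are Cauchy–Riemann operators, up to bundle isomorphisms and terms of order zero. We use two classical facts about such operators; see [19] and [9, §20.1].

* **(F1)** For integers $m\ge0$, the Riemann–Hilbert operator $\omega\mapsto(\mathcal D\omega,\omega(\partial_\theta)|_{\partial M})$ is Fredholm from $H^{m+1}$ to $H^m\times H^{m+1/2}(\partial M)$. Its kernel is smooth, and its range is the annihilator of a space of smooth sections independent of $m$. An $H^1$ solution with data in the target space lies in $H^{m+1}$, with norm bounded by that of the data plus $|\omega|_1$.
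* **(F2)** A solution of $\mathcal D^*\sigma=0$ that vanishes on an open set vanishes identically.

If $\sigma\in H^1_0$ and $\mathcal D^*\sigma=0$, we extend $\sigma$ by zero across $\partial M$ and conclude from (F2) that $\sigma=0$. Hence the Dirichlet problem for the strongly elliptic operator $\mathcal D\mathcal D^*$ has a solution operator

$$\mathcal G:H^m\to H^{m+2}\cap H^1_0,\qquad m\ge-1.$$

By Korn's inequality, $w\mapsto\omega$ is an isomorphism from $\mathcal T^m$ onto $\ker\mathcal D\cap H^{m+1}$ for integers $m\ge0$.

**Lemma 6.1.** *There is a symmetric bilinear map $B$ that satisfies $LB(u,w)=du\odot dw$ and (3.1).*

*Proof.* Extend $r_*$ to a positively curved immersion of a slightly larger surface $M'$. For a symmetric tensor $q$ supported in a fixed compact subset of the interior of $M'$, let $q^\perp$ be its component in $h^\perp$. Define $w[q]$ by

$$\omega=\mathcal D^*\mathcal Gq^\perp,\qquad f=(\operatorname{sym}\nabla\omega-q):h/|h|^2.$$

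Then $Lw[q]=q$, and $q\mapsto w[q]$ is bounded on $H^m$ for $-1\le m\le s$.

Let $u\mapsto\tilde u$ be an extension operator that is bounded on $H^0,\dots,H^s$ and has values supported in that compact set. Put $B(u,w)=w[d\tilde u\odot d\tilde w]|_M$. The second estimate in (3.1) follows from $H^{7/8}\cdot H^{7/8}\subset H^{3/4}$.

For the first estimate, work in local coordinates and let $\operatorname{inc}q=2\partial_1\partial_2q_{12}-\partial_1^2q_{22}-\partial_2^2q_{11}$. The third derivatives cancel in

$$\operatorname{inc}(du\odot dw)=\partial_1^2u\cdot\partial_2^2w+\partial_2^2u\cdot\partial_1^2w-2\,\partial_1\partial_2u\cdot\partial_1\partial_2w.$$

If $Lw=q$, we also have

$$\partial_i\partial_jw\cdot\partial_kr_*=\partial_iq_{jk}+\partial_jq_{ik}-\partial_kq_{ij}-\partial_i\partial_jr_*\cdot\partial_kw.$$

Combine this with the previous identity for $u=r_*$. We find that $\operatorname{cof}h:\partial^2w-(\operatorname{inc}q)N$ is a linear combination of $\partial q$ and $\partial w$ with smooth coefficients. Interior regularity for this elliptic equation gives

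$$|w[q]|_{H^m(M)}\le C\big(|q|_{m-1}+|\operatorname{inc}q|_{m-2}\big),\qquad m=0,\dots,s,$$

where the last norm is summed over finitely many charts. For $q=d\tilde u\odot d\tilde w$, the right side is at most $C|u|_s|w|_m$, because $H^{s-2}$ multiplies $H^j$ for $|j|\le s-2$. $\square$

### 6.2. Boundary coordinates

**Lemma 6.2.** *There are $X^m$ and $\ell$ with the properties listed at the start of Section 3. There is also a map $\ell^\flat$, defined in the proof, that is an isomorphism $\mathcal T^m\to X^m$ for every integer $m\ge0$. Moreover,*

$$|Y|_1\le C\big(|\partial_\theta Y|_{L^2(\xi<\xi_0)}+|Y|_0\big)\qquad(Y\in\mathcal T^1).\tag{6.1}$$

*Proof.* Write $\omega_\theta=\omega(\partial_\theta)$. By (F1), the traces $\omega_\theta|_{\partial M}$ of elements of $\mathcal T^m$ form the annihilator, in $H^{m+1/2}(\partial M)$, of a fixed finite-dimensional space of smooth functions.

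Choose $k_0\ge0$ so that no nonzero element of that space has all its Fourier modes $|k|\le k_0$ equal to zero. Let $P$ remove these modes. Then $w\mapsto P\omega_\theta|_{\partial M}$ maps $\mathcal T^m$ onto $PH^{m+1/2}(\partial M)$. By (F1), its kernel has a basis of smooth fields $w_1,\dots,w_d$ independent of $m$. Therefore

$$\ell^\flat w=\big(P\partial_\theta(\omega_\theta|_{\partial M}),\ (\langle w,w_j\rangle)_{j\le d}\big)$$

is an isomorphism $\mathcal T^m\to X^m$.

The trace is not defined on all of $L^2$, so we replace it by an average. For $0<\delta\le\xi_0$, put $\delta_k=\delta/(1+|k|)$ and

$$\widehat{\gamma u}(k)=\frac1{\delta_k}\int_0^{\delta_k}\hat u(k,\xi)\,d\xi.$$

The Cauchy–Schwarz inequality gives

$$|\gamma u|_{H^{m-1/2}(\partial M)}\le C\delta^{-1/2}|u|_{H^m(\xi<\xi_0)},\qquad\big|\gamma u-u|_{\partial M}\big|_{H^{m+1/2}(\partial M)}\le C\delta^{1/2}|u|_{m+1}.$$

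Define

$$\ell w=\big(P\gamma(w\cdot\partial_\theta^2r_*),\ (\langle w,w_j\rangle)_{j\le d}\big).$$

It is bounded from $H^m$ to $X^m$. On $\mathcal T^m$ we have $w\cdot\partial_\theta^2r_*=\partial_\theta\omega_\theta$ and $|\omega|_{m+1}\le C|w|_m$. Since $\gamma$ commutes with $\partial_\theta$, it follows that $\ell-\ell^\flat=O(\delta^{1/2})$ there. We fix $\delta$ so small that $\ell$ is invertible on $\mathcal T^0,\dots,\mathcal T^s$.

The operator $\ell_\tau$ is obtained from $\ell$ by composing the smooth fields $\partial_\theta^2r_*$ and $w_j$ with $\Phi_\tau$. Hence it is smooth in $\tau$ in operator norm. Finally, $|Y|_1\le C(|\partial_\theta\ell Y|_0+|\ell Y|_0)$, and the first bound on $\gamma$ gives (6.1). $\square$

### 6.3. Smoothness up to the edge

**Lemma 6.3.** *Let $x(t)$ be a smooth curve in $X^\infty$ with $(0,x)\in\mathcal O$. Then $r=R(0,x)$ is smooth in time and space, up to $\partial M$. Its derivatives of order at most $k$ at time $t$ are bounded in terms of $|\partial_t^ix(t)|_{s+k-i}$, $0\le i\le k$.*

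*Proof.* Since $r\circ\Phi_\tau=R(\tau,S_\tau x)$, the fields $\partial_t^i(\zeta\partial_\theta)^jr$ with $i+j\le k$ obey such bounds in $H^s\subset C^{4,1/2}$.

Near any point of $M$, choose a basis of constant vectors $\mathbf c$ with $\mathbf c\cdot N>0$. Each function $u=\mathbf c\cdot r$ satisfies Darboux's equation

$$\det\nabla^2u=K(|\mathbf c|^2-|\nabla u|^2),\qquad\nabla^2u=(\mathbf c\cdot N)h>0.$$

Interior Schauder estimates for this equation and its time derivatives prove the claim away from $\partial M$.

For $\xi<\xi_0$ we have $(\nabla^2u)_{\theta\theta}>0$. The equation then expresses $\partial_\xi^2u$ as a smooth function of $\theta$, $\xi$, $\partial u$ and $\partial_\theta\partial u$. The claim follows by induction on the number of $\xi$-derivatives. $\square$
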